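\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\renewcommand\P{\mathbb{P}}
\newcommand\Alt{\operatorname{Alt}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\diam{\operatorname{diam}}
\newcommand\tr{\operatorname{tr}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Alternating groups have almost polynomial diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every connected Cayley graph of $\Alt(n)$ or $\Sym(n)$ has diameter at most $n^{O((\log\log n)^{5/2})}$. Babai's conjecture predicts a bound of $n^{O(1)}$, and Helfgott and Seress obtained $n^{O((\log n)^3\log\log n)}$. The main ingredient is a product theorem for sets of permutations, and the proof does not use the classification of finite simple groups. Using the classification, the bound extends to all transitive permutation groups of degree $n$.
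\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the speed with which an arbitrary generating set fills out the alternating group. All our generating sets are symmetric and contain the identity, and $S^m$ denotes the set of products of $m$ elements of $S$.

\begin{definition}[Diameter]
The \emph{diameter} $\diam(G)$ of a finite group $G$ is the least $m$ such that $S^m=G$ for every generating set $S$ of $G$.
\end{definition}

Babai's conjecture \cite[Conjecture 1.7]{bs92} asserts that $\diam(G)\leq(\log|G|)^{O(1)}$ for all non-abelian finite simple groups. For groups of Lie type of bounded rank this follows from the product theorem of Helfgott \cite{helfgott}, Breuillard--Green--Tao \cite{bgt-announce,bgt} and Pyber--Szab\'o \cite{ps}: a generating set $A$ satisfies either $|A^3|\geq|A|^{1+c}$ or $A^3=G$, where $c>0$ depends on the rank.

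For $\Alt(n)$ the conjecture asks for a bound polynomial in $n$. Here the product theorem fails, since a very large subgroup together with one further element can generate the whole group and yet hardly grow. We exclude such examples by requiring that the set already mixes short tuples of points.

\begin{definition}[Mixers]
Let $\Omega_r$ be the set of $r$-tuples of distinct elements of $[n]=\{1,\dots,n\}$. A symmetric probability measure $\nu$ on $\Alt(n)$ is an \emph{$r$-mixer} if the averaging operator $\psi\mapsto\nu\psi:=\E_{g\sim\nu}\,\psi\circ g$ has norm at most $n^{-100}$ on the functions of mean zero in $L^2(\Omega_r)$. A set \emph{supports} $\nu$ if it has $\nu$-measure $1$.
\end{definition}

An $r$-mixer is also a $k$-mixer for all $k\leq r$. The diameter problem now falls into two parts. One must show that sets supporting a mixer of polylogarithmic order grow quickly, and one must find such a mixer in a ball of small radius.\vspace{11pt}

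\noindent\textsc{notation.} Throughout, $n$ is sufficiently large and $L:=\log n$. Logarithms are natural. The letters $c,C$ denote positive absolute constants, and implied constants are absolute unless a subscript says otherwise. We write $(n)_k=|\Omega_k|$. If $A$ is a set of permutations and $\Sigma$ is a tuple then $A\Sigma=\{a\Sigma:a\in A\}$; the size of this set does not depend on the ordering of $\Sigma$. We write $A_\Sigma$ for the set of elements of $A$ fixing each point of $\Sigma$. Random choices are uniform unless stated otherwise, $L^2$ norms refer to uniform probability measures, and $H$ is Shannon entropy. Finally, $[g,h]=ghg^{-1}h^{-1}$.

\section{Statement of results}

Babai and Seress \cite{bs88} showed that $\diam(\Alt(n))\leq\exp((1+o(1))\sqrt{n\log n})$. This stood until the following result \cite{hs}, whose proof depends on the classification of finite simple groups. See \cite{emst} for a recent account of the subject.

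\begin{theorem}[Helfgott--Seress]
The groups $\Alt(n)$ and $\Sym(n)$ have diameter at most $n^{O((\log n)^3\log\log n)}$.
\end{theorem}

Our main result removes all powers of $\log n$ from the exponent.

\begin{theorem}\label{main}
The groups $\Alt(n)$ and $\Sym(n)$ have diameter at most $n^{O((\log\log n)^{5/2})}$.
\end{theorem}

Thus $\log\diam(\Alt(n))=(\log n)^{1+o(1)}$. We do not reach the conjectured polynomial bound; the remaining losses are discussed in \S\ref{app-sec}.

Call a permutation \emph{small} if it is not the identity and moves fewer than $n/4$ points. It is enough to find a small permutation of short word length, because of the following elementary theorem \cite{bbs}.

\begin{theorem}[Babai--Beals--Seress]\label{bbs-thm}
If a generating set $S$ of $\Alt(n)$ contains a small permutation then $S^m=\Alt(n)$ for some $m\leq n^{O(1)}$.
\end{theorem}

Until a small permutation appears, we have the following growth statement.

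\begin{theorem}[Product theorem]\label{product}
There are constants $C_*,c>0$ with the following property. Let $A\subseteq\Alt(n)$ be symmetric and contain the identity. Suppose that $A$ supports an $\lceil L^5\rceil$-mixer and that $\log|A|\geq L^{C_*}$. Then either $A^2$ contains a small permutation, or
\[ |A^{\lfloor L^{12}\rfloor}|\geq|A|^{1+c\frac{\log\log|A|}{\log n}}.\]
\end{theorem}

A product theorem for $\Alt(n)$ of a different kind, with products of superpolynomial length, was given by Helfgott \cite{helfgott-unified}.

As in \cite{bgt-announce}, the proof plays orbits against stabilisers. Suppose that $|A|\approx n^K$. We first show that a small power of $A$ moves a typical $K$-tuple to nearly $n^K$ places. We then use commutators to show that many elements nevertheless fix this tuple. The commutators come from applying the pigeonhole principle to setwise stabilisers, an idea used by Helfgott and Seress and going back to work of Babai \cite{babai} and Pyber \cite{pyber} on doubly transitive groups. What is new is that mixers can be transferred into point stabilisers at only an additive cost in word length. We therefore never have to run a long random walk in a subgroup, and there is no induction on $n$.

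Section \ref{model-sec} presents this transfer in its simplest form, and Theorem \ref{product} is proved in \S\ref{product-sec}. Mixers are constructed in \S\ref{mixer-sec} from an initial growth estimate, which is proved in \S\ref{initial-sec}. The pieces are assembled in \S\ref{proof-sec}.

\section{An amplification of Bochert's argument}\label{model-sec}

We begin with a lemma saying that a highly symmetric function of a set becomes almost constant when the set is slightly enlarged or reduced. Related principles underlie the sharp threshold theorem of Bourgain and Kalai \cite{bk} and the work of Abbe and Sandon \cite{as} on Reed--Muller codes.

For $e\in\{1,2\}$, let $\Omega^e_k$ be the set of pairs $(z;\Sigma)$ in which $z\in\Omega_e$ and $\Sigma$ is a $k$-element set disjoint from $z$. For $k'<k$, let $D:L^2(\Omega^e_k)\to L^2(\Omega^e_{k'})$ average over supersets, and let $U:L^2(\Omega^e_{k'})\to L^2(\Omega^e_k)$ average over subsets, with $z$ kept fixed. These operators are adjoint and commute with $\Sym(n)$.

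\begin{lemma}[Averaging]\label{avg}
Let $0\leq k'<k\leq0.9n$, let $\nu$ be an $r$-mixer with $r\geq2$, and let $T$ be $D$ or $U$. If $\psi$ takes values in $[0,1]$ then
\[ \|T(\nu\psi)-\E\psi\|_2\leq n^{-100}+(k'/k)^{(r-2)/2}.\]
\end{lemma}

\begin{proof}
Fix $z$ and put $N=n-e$. We use the standard decomposition of the Johnson scheme \cite{delsarte}. The functions on $i$-subsets of an $N$-set form an orthogonal sum of irreducible modules $V_d$, where $V_0+\dots+V_d$ is spanned by the indicators of the events $\Sigma\supseteq I$ with $|I|\leq d$. Deleting a random point and then adding a random point acts on $V_d$ as the scalar
\[ \frac{(i-d)(N-i-d+1)}{i(N-i+1)}\leq\Big(1-\frac1i\Big)^d.\]
Multiplying over $k'<i\leq k$, we see that $T$ has norm at most $(k'/k)^{d/2}$ on $V_d$.

Now split $\psi-\E\psi$ into its parts with $d\leq r-e$ and $d>r-e$. This splitting is invariant under $\Sym(n)$, and the second part is handled by the bound just given. The first part has mean zero and lies in a quotient of a sum of copies of $L^2(\Omega_r)$. Hence $\nu$ contracts it by a factor $n^{-100}$.
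\end{proof}

The next lemma is due to Bochert \cite{bochert} in the case of groups.

\begin{lemma}[Bochert]\label{bochert-lem}
Let $Y$ be a set of more than $(F)_{\lfloor F/2\rfloor}$ bijections between two sets of size $F$. Then the commutator of some two elements of $Y^{-1}Y$ is a $3$-cycle.
\end{lemma}

\begin{proof}
Let $B$ be a set of least size which is fixed pointwise by no nontrivial element of $Y^{-1}Y$. Then $|Y|\leq(F)_{|B|}$, so $|B|>F/2$. By minimality, some nontrivial $a\in Y^{-1}Y$ fixes the complement of $B$ pointwise. Let $x$ be moved by $a$. Again by minimality, some $b\in Y^{-1}Y$ fixes $B\setminus\{x\}$ pointwise and moves $x$. The supports of $a$ and $b$ meet only in $x$, so $[a,b]$ is a $3$-cycle.
\end{proof}

These two lemmas already give growth. The argument is a model for the proof of Theorem \ref{product}, and we shall also need its conclusion.

\begin{proposition}\label{model}
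Let $R=\lceil10^4L\rceil$, and let $S$ generate $\Alt(n)$. If $S^{m_0}$ supports an $R$-mixer then for each fixed $C$ there is $m\leq m_0n^{O_C(\log L)}$ with $\log|S^m|\geq L^C$.
\end{proposition}

\begin{proof}
Say that $m$ \emph{reaches} $K$ if the proportion of pairs $(\mathbf x,\mathbf y)\in\Omega_K^2$ with $\mathbf y\notin S^m\mathbf x$ is at most $\sum_{R\leq i<K}i^{-2}$. This sum is less than $1/2$. The $R$th convolution power of the mixer $\nu$ has all its transition probabilities on $\Omega_R$ positive, so $Rm_0$ reaches $R$.

Suppose that $m\geq m_0$ reaches $K$, where $R\leq K\leq L^C$. Put
\[ j=\lfloor K\log K/(100L)\rfloor,\qquad F=K+2j+3.\]
We claim that $Km$ reaches $K+j$.

At least a quarter of the $F$-sets $\Phi$ satisfy $|S^m\Phi|\geq(n)_K/4$, where $\Phi$ is ordered arbitrarily. By the pigeonhole principle, $S^m$ then induces at least $F!/(4n^{2j+3})$ bijections from $\Phi$ to a single $F$-set. As $n^{2j+3}\leq K^{K/40}$, Lemma \ref{bochert-lem} gives an element of $S^{8m}$ which preserves $\Phi$ and acts on it as a $3$-cycle.

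For $(x,y;\Sigma)\in\Omega^2_{K+2j}$, let $\psi(x,y;\Sigma)$ be $1$ if $y\in(S^{8m})_\Sigma\,x$ and $0$ otherwise. We have shown that $\E\psi\geq1/(4F^3)$. Apply Lemma \ref{avg} with $k=K+2j$ and $k'=i$, where $K\leq i<K+j$. The error is at most $n^{-100}+e^{-jR/3K}\leq K^{-10}$. Thus $D(\nu\psi)$ vanishes on a proportion at most $i^{-2}$ of $\Omega^2_i$. Wherever $D(\nu\psi)(x,y;\Sigma')>0$, conjugation by an element of $S^{m_0}$ shows that $y\in(S^{10m})_{\Sigma'}\,x$.

Now take random $\mathbf x,\mathbf y\in\Omega_{K+j}$. Match the first $K$ coordinates using $S^m$, and then match the others one at a time. Once $i$ coordinates have been matched, by an element depending only on those coordinates, the current position of $x_{i+1}$ and its target $y_{i+1}$ are independent and uniform outside $\{y_1,\dots,y_i\}$. So this step costs $10m$ letters and fails with probability at most $i^{-2}$. Since $1+10j\leq K$, the claim follows.

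Each application of the claim increases $\log m$ by $\log K$, and increases $\log K$ by at least $c(\log K)/L$. Hence we reach some $K\geq L^C$ after increasing $\log m$ by $O_C(L\log L)$. At that point $|S^m|\geq(n)_K/2\geq e^K$.
\end{proof}

\section{Sets that support a mixer}\label{product-sec}

In this section we prove Theorem \ref{product}. The last argument placed one point at a time, which is too expensive when $K$ is large. We shall use entropy to place many points at once.

Let $A$ be as in the theorem, let $\nu$ be its mixer, and suppose that $A^2$ contains no small permutation. Put $f=\log|A|$, and let $K$ be maximal with $(n)_K\leq|A|$. Distinct elements of $A$ agree on at most $3n/4$ points, so $K\leq3n/4+1$, and $K=(1+o(1))f/L$. Set
\[ t=\lfloor10^{-4}K\log K/L\rfloor,\qquad j=\lfloor t/1000\rfloor,\qquad B=A^{\lfloor5L^{11}\rfloor}.\]
If $C_*$ is large then $t\geq K^{0.9}$ and $j\geq K/L$.

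\begin{lemma}[Orbits are large]\label{orbits}
For random $\Sigma\in\Omega_K$ we have $\E\log|B\Sigma|\geq KL-tL/100$.
\end{lemma}

\begin{proof}
Let $a$ be uniform on $A$. Let $h(k)$ be the mean of $H(a|_\Sigma)$ over $k$-sets $\Sigma$, and put $\rho(k)=h(k+1)-h(k)$. Thus $\rho(k)$ is the mean entropy of $ax$ given $a|_\Sigma$, for $x\notin\Sigma$. It is nonincreasing in $k$ and lies in $[0,L]$.

Two distinct elements of $A$ agree on a random $k$-set with probability at most $(3/4)^k$. Hence $h(k)\geq f-\log2$ for $k=\min(n,\lceil4f\rceil)$. On the other hand $h(K-j)\leq\log(n)_{K-j}\leq f-jL/2$. It follows that
\begin{equation}\label{slope}
\rho(K-j)\geq\frac{jL/2-1}{4f+1}\geq\frac1L.
\end{equation}

Let $q=\lceil L^5\rceil$. Divide the integers in $[0,K-2j)$ into at most $qL+1$ intervals, on each of which $\rho(\,\cdot+j)$ varies by at most $1/q$. Let $[k,k+s)$ be one of them. We shall prove that
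\begin{equation}\label{window}
\E\log|(A^{4q})_{\Sigma'}\,\mathbf x|\geq s\,(L-O(\log L)),
\end{equation}
where $\Sigma'$ is a random $k$-set and $\mathbf x$ is a random $s$-tuple of distinct points outside it.

Given $\Sigma'$, choose an \emph{environment} $(\gamma,\Sigma,a)$ as follows: $\gamma$ has law $\nu$, $\Sigma$ is a random $(k+j)$-set containing $\gamma\Sigma'$, and $a$ is random in $A$. Given the environment, choose $a'$ at random among the elements of $A$ which agree with $a$ on $\Sigma$, and put
\[ u=\gamma^{-1}a^{-1}a'\gamma\in(A^4)_{\Sigma'}.\]
Take $q$ independent copies $u_1,\dots,u_q$, each with its own environment, and let $w=u_q\cdots u_1$. Below, entropies are computed with $\Sigma'$, $\mathbf x$ and the environments fixed, and $\E$ averages over these.

\emph{One point.} Let $Q(x,y)=\P_{a'}(a^{-1}a'x=y)$. This is a doubly stochastic matrix on $[n]\setminus\Sigma$ which depends on $\Sigma$ and $a$. Define
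\[ \psi_1(x;\Sigma)=1-\E_a\sum_yQ(x,y)^2,\qquad\psi_2(x,x';\Sigma)=\E_a\sum_yQ(x,y)Q(x',y)\]
on $\Omega^1_{k+j}$ and $\Omega^2_{k+j}$. Then $\E\psi_2\leq1/(n-k-j-1)$. If $p$ is the mean of $1-\max_yQ(x,y)$, then \eqref{slope}, Fano's inequality and concavity give
\[ 1/L\leq-p\log p-(1-p)\log(1-p)+pL.\]
Hence $\E\psi_1\geq p\geq L^{-3}$. By Lemma \ref{avg}, each $D(\nu\psi_e)$ is within $2n^{-100}$ of its mean in $L^2$. So for all but a proportion $1/n$ of the sets $\Sigma'$, it is within $n^{-2}$ of its mean for every choice of $x$ and $x'$.

Fix such a $\Sigma'$. Let two walkers start at the same point $x\notin\Sigma'$, and let them use the same environments but independent choices of $a'$. Averaged over the environments, their joint motion is a Markov chain. When together, they separate with probability
\[ \Big(1-\frac j{n-k}\Big)D(\nu\psi_1)\geq\frac1{3L^3}.\]
When apart, they meet with probability at most $D(\nu\psi_2)\leq5/n$; note that they cannot meet if either is in $\gamma^{-1}\Sigma$. After $q$ steps they are therefore together with probability at most $(1-1/3L^3)^q+5q/n\leq6q/n$. Entropy is at least minus the logarithm of the collision probability. By Jensen's inequality, and allowing for the exceptional $\Sigma'$, we obtain
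\begin{equation}\label{onepoint}
\E H(wx)\geq L-O(\log L).
\end{equation}

\emph{Many points.} Write $I(u;\mathbf x)=\sum_iH(ux_i)-H(u\mathbf x)$. This is the relative entropy of the law of $u\mathbf x$ with respect to the product of its marginals. Conditioning on $a|_\Sigma$ makes it small, as in \cite{rt}. Indeed, given that exactly $s'$ coordinates of $\gamma\mathbf x$ lie outside $\Sigma$, the mean of $I(u;\mathbf x)$ is
\[ \sum_{i=0}^{s'-1}\big(\rho(k+j)-\rho(k+j+i)\big)\leq s/q.\]
With the environments fixed, compare the trajectory $(u_1\mathbf x,u_2u_1\mathbf x,\dots,w\mathbf x)$ with the process in which the $s$ points move independently, with the same one-point transition probabilities. The chain rule and the data processing inequality for relative entropy give
\[ I(w;\mathbf x)\leq\sum_{l=1}^q\E_{u_1,\dots,u_{l-1}}I(u_l;u_{l-1}\cdots u_1\mathbf x).\]
Given $\Sigma'$, the tuple $u_{l-1}\cdots u_1\mathbf x$ is uniform and independent of the $l$th environment. Thus $\E I(w;\mathbf x)\leq s$. Together with \eqref{onepoint} this gives $\E H(w\mathbf x)\geq s(L-O(\log L))$, which implies \eqref{window}.

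For any sets of permutations $X,Y$ we have $|XY(\Sigma',\mathbf x)|\geq|X\Sigma'|\,|Y_{\Sigma'}\mathbf x|$. Since $4q(qL+1)\leq5L^{11}$, summing \eqref{window} over the intervals yields
\[ \E\log|B\Sigma|\geq KL-2jL-O(K\log L).\]
As $\log K\geq(C_*-2)\log L$, the last term is at most $tL/200$ when $C_*$ is large.
\end{proof}

\begin{lemma}[Stabilisers are large]\label{stabs}
With probability at least $0.9$, a random $K$-set $\Sigma$ satisfies $|(B^8)_\Sigma|\geq n^{0.4t}$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a random set of size $F=K+t$, and write $|B\Phi|=(n)_Fe^{-\delta}$. By Lemma \ref{orbits}, $\E\delta\leq1.01tL$. By the pigeonhole principle, $B$ induces a set $Y$ of at least $F!e^{-\delta}$ bijections from $\Phi$ to a single $F$-set.

Partition $\Phi$ at random into sets $\Sigma_1,\Sigma_2,T$ of sizes $\lfloor K/2\rfloor,\lceil K/2\rceil,t$, and put $\Sigma=\Sigma_1\cup\Sigma_2$. Let $X_i\subseteq\Sym(T)$ be induced by those elements of $B^2$ which preserve all three parts and fix $\Sigma_i$ pointwise.

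We first show that $X_i$ is large. Let $\pi$ be uniform on $Y$ and put $F'=F-|\Sigma_i|\geq K/2$. The entropy of $\pi$ given $\pi|_{\Sigma_i}$ is at least $\log F'!-\delta$. By Han's inequality, the mean over $T$ of the entropy of $\pi|_T$ given $\pi|_{\Sigma_i}$ is at least $t\log(F'/e)-t\delta/F'$. Conditioning also on the set $\pi(T)$ loses at most $\log\binom{F'}t\leq t\log(eF'/t)$. The entropy that remains is at most $\log|X_i|$, because $\pi^{-1}\pi'$ induces an element of $X_i$ whenever $\pi,\pi'$ agree on $\Sigma_i$ and $\pi(T)=\pi'(T)$. Therefore
\[ \E\big(t\log t-\log|X_i|\big)\leq2t+2t\,\E\delta/K\leq3\cdot10^{-4}\,t\log t.\]
By Markov's inequality, with probability at least $0.98$ both $X_1$ and $X_2$ have at least $t^{0.95t}$ elements.

Suppose that this is so. The number of permutations of $T$ with at least $\beta t$ cycles is at most $2^tt^{(1-\beta)t}$. Hence some $a\in X_1$ has fewer than $0.1t$ cycles, and its centraliser has order at most $t^{0.1t}$. As $b$ ranges over $X_2$, the commutator $[a,b]$ thus takes at least $t^{0.85t}$ values, of which at least $t^{0.8t}$ have fewer than $0.3t$ cycles. Each of these is induced by an element of $B^8$ which fixes \emph{both} $\Sigma_1$ and $\Sigma_2$ pointwise.

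For a proportion at least $0.9$ of the sets $\Sigma$, this conclusion holds for at least half of the $t$-sets $T$ disjoint from $\Sigma$. A single permutation of $[n]$ has at most $n^{0.3t}$ invariant $t$-sets made up of fewer than $0.3t$ cycles. Double counting gives
\[ |(B^8)_\Sigma|\geq\frac12\binom{n-K}t t^{0.8t}n^{-0.3t}\geq\frac12\,5^{-t}n^{0.5t}\geq n^{0.4t}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
By Lemma \ref{orbits} and Markov's inequality, $|B\Sigma|\geq n^{K-0.1t}$ with probability at least $0.9$. Choose $\Sigma$ for which this and the conclusion of Lemma \ref{stabs} both hold. Then $|B^9|\geq n^{K+0.3t}$, whereas $|A|<n^{K+1}$. Thus $\log|B^9|\geq f+tL/5\geq f+cf(\log f)/L$.
\end{proof}

\section{From growth to mixers}\label{mixer-sec}

The obvious bound for the radius needed to support an $R$-mixer is $n^{O(R)}$. We do much better whenever a ball is known to be moderately large.

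\begin{proposition}\label{mixers}
There is a constant $C_1$ with the following property. Let $S$ generate $\Alt(n)$, with $|S|\leq n^2$, and let $R\leq L^6$. If
\begin{equation}\label{ball}
\log|S^m|>C_1(R+L)L\log L,
\end{equation}
then $S^{m'}$ supports an $R$-mixer for some $m'\leq m^2n^{O((\log L)^{5/2})}$.
\end{proposition}

The idea is that an almost invariant function on tuples gives rise to a rigid combinatorial structure which most of $S^m$ respects, and this forces $S^m$ to be small. The argument is related to Babai's splitting method \cite{babai}.

\begin{proof}
Let $\mu$ be the average of the point mass at the identity and the uniform measure on $S$, and let $\gamma_k$ be its spectral gap on $\Omega_k$. Put $r_0=\lceil(\log L)^{5/2}\rceil$. The walk on $\Omega_{r_0}$ is connected and each edge has probability at least $1/2n^2$, so $\gamma_{r_0}\geq n^{-3r_0}$. It suffices to show that
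\[ \gamma_{2^ir_0}\geq n^{-3r_0-C_0i}m^{-2}\qquad\text{whenever }2^{i-1}r_0<R,\]
where $C_0$ is a large constant, since a convolution power of $\mu$ is then the required mixer. If this fails, then its first failure gives $r$ with $r_0\leq r<R$ and
\begin{equation}\label{drop}
\gamma_{2r}\leq n^{-C_0}\min(\gamma_r,m^{-2}).
\end{equation}
We shall derive a contradiction. Let $\nu$ be the $\lceil100L/\gamma_r\rceil$th convolution power of $\mu$, which is an $r$-mixer. Call $\nu$ and the uniform measure on $S^m$ the \emph{test measures}. Put $\eps=e^{-r_0/100}$ and $u=\lceil3\log L\rceil$. Note that $\eps=n^{-o(1)}$, while $\eps$ is smaller than any fixed power of $L^{-u}$.

A \emph{colouring} is a function on $[n]^2$. It \emph{separates} two points if they lie in different orbits of its automorphism group. The \emph{join} of several colourings records all of their colours. A \emph{structure of level $k$} assigns a colouring $\chi_\Sigma$ to each $\Sigma\in\Omega_k$. It is \emph{stable} if
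\[ \P(\chi_{g\Sigma}\neq g\chi_\Sigma)\leq n^{-200}\]
when $\Sigma$ is random and $g$ is drawn from either test measure. In that case the law of the random colouring $\chi=\chi_\Sigma$ changes by at most $n^{-200}$ on replacing $\chi$ by $g\chi$, with $g\sim\nu$.

Independent copies of structures are joined by splitting a longer tuple into blocks. All levels below are $L^{O(1)}$. Requiring the blocks to be disjoint therefore changes probabilities by at most $n^{-1/2}$, and increases them by a factor of at most $2$.

\medskip
\emph{Step 1: stable structures rarely separate points.} We claim that
\begin{equation}\label{rare}
\begin{gathered}
\text{a stable structure of level at most $4ru+1$ separates}\\
\text{a random pair of points with probability less than $\eps^5$.}
\end{gathered}
\end{equation}
Suppose that a structure of level $k$ violates this; we may assume that $k\geq1$. For $(x,y;\Sigma)\in\Omega^2_k$, let $\psi(x,y;\Sigma)$ be the proportion of orderings of $\Sigma$ whose colouring separates $x$ and $y$. Then $\E\psi\geq\eps^5/2$, and stability gives $\|\psi-\nu\psi\|_2\leq2n^{-100}$. By Lemma \ref{avg} and Chebyshev's inequality, $U\psi\geq\eps^5/4$ on all but a proportion $O(\eps^{-10}(2^{-r}+n^{-200}))$ of $\Omega^2_{2k}$.

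Choose $n$ random injections $[k]\to[2k]$, and join the colourings of the corresponding subtuples. For some choice we obtain a structure of level $2k$ which fails to separate a random pair of distinct points with probability at most $\alpha=2^{-r/2}+n^{-1/2}$. By stability, and because $\nu$ mixes pairs, the failure probability is at most $2\alpha$ for \emph{each} pair of distinct points.

Now join $O(1+L/r)$ independent copies. The result has level $k_1=O((r+L)\log L)$, and with probability $1-o(1)$ it separates all pairs. Hence there is $\Sigma\in\Omega_{k_1}$ such that $\Aut(\chi_\Sigma)$ is trivial and $\chi_{g\Sigma}=g\chi_\Sigma$ for at least half of the elements $g\in S^m$. Each such $g$ is determined by $g\Sigma$. Thus $|S^m|\leq2n^{k_1}$, which contradicts \eqref{ball} if $C_1$ is large. This proves \eqref{rare}.

Call an orbit \emph{large} if it has at least $(1-\eps)n$ points. By \eqref{rare}, each structure in question has a large orbit with probability at least $1-\eps^4$.

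\medskip
\emph{Step 2: a nontrivial structure.} We next find a stable structure of level less than $2r$ which, with probability at least $1/8r$, has a large orbit on which its automorphism group is not $2$-transitive.

Take an eigenfunction of $\mu$ on $\Omega_{2r}$ with eigenvalue $1-\gamma_{2r}$. Let $\phi$ be its positive part, with sign and normalisation chosen so that $\phi$ vanishes on at least half of $\Omega_{2r}$ and $\|\phi\|_2=1$. Then $\mu\phi\geq(1-\gamma_{2r})\phi$. It follows that $\|\phi\circ s-\phi\|_2\leq2n\sqrt{\gamma_{2r}}$ for $s\in S$, and that $\E_{g\sim\nu}\|\phi\circ g-\phi\|_2^2=O(L\gamma_{2r}/\gamma_r)$. By \eqref{drop}, the density $p=\phi^2$ satisfies
\begin{equation}\label{density}
\E|p(g\Sigma)-p(\Sigma)|\leq n^{2-C_0/2}
\end{equation}
for both test measures.

The objects below are obtained from $p$ by boundedly many conditional expectations, thresholdings at random heights, and union bounds over $[n]$ or $[n]^2$. By \eqref{density}, the heights can be fixed so that all these objects are equivariant up to an error $n^{O(1)-C_0/2}$ under both test measures. We choose $C_0$ so that this error is at most $n^{-201}$. Joins of up to $n$ copies will then still be stable.

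Let $p_k$ be the conditional expectation of $p$ given the first $k$ coordinates. Let $e_k$ be the indicator of $p_k>\tau$, with a common threshold $\tau\in(1/4,3/4)$. Since $e_0=1$ and $\P(e_{2r}=0)\geq1/2$, some $k<2r$ has $\P(e_k=1,\ e_{k+1}=0)\geq1/4r$. Now $p_k(\Sigma)$ is the average of $p_{k+1}(\Sigma,\cdot)$. So with probability at least $1/4r$ the function $e_{k+1}(\Sigma,\cdot)$ is nonconstant on $[n]\setminus\Sigma$.

When it is nonconstant, let $w(\Sigma)\in[0,1]^n$ be the uniform probability vector on its smaller level set, taking the level set of $1$ in a tie. Otherwise let $w(\Sigma)=0$. For $l\leq k$, let $w_l$ be the conditional expectation of $w$ given the first $l$ coordinates, and let $\beta_l$ be $n$ times the $\lceil n/2\rceil$th smallest entry of $w_l$. Then $\beta_k=0$. The vector $w_0$ is almost invariant under $\nu$, hence almost constant, and so $\beta_0\geq1/5r$.

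For each $l<k$ define a structure of level $l$. Colour $(x,y)$ by the $y$th entry of $w_{l+1}(\Sigma,x)$, rounded to a randomly shifted grid of mesh $n^{-3}$, and use a special colour if $x\in\Sigma$. Suppose that the automorphism group is $2$-transitive on a large orbit $\mathcal O$. Then there is $\xi=O(1/n)$ such that these entries equal $\xi+O(n^{-3})$ for all distinct $x,y\in\mathcal O$. Averaging over all $x$ gives
\[ \sum_{y\in\mathcal O}|w_l(\Sigma)(y)-\xi|=O(\eps).\]
Consequently $\beta_l=n\xi+O(\eps)$, and $\beta_{l+1}=\beta_l+O(\eps)$ whenever the next coordinate lies in $\mathcal O$.

If none of these $k$ structures had the required property, then with probability at least $1-k(1/8r+O(\eps))>0$ this would hold for all $l<k$. We would get $\beta_0=O(r\eps)$, which is false.

Let $\chi_1,\dots,\chi_u$ be independent copies of the structure so obtained, and let $\chi^{(i)}$ be the join of the first $i$ of them.

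\medskip
\emph{Step 3: these structures are block systems.} For a colouring with a large orbit $\mathcal O$, let $N$ be $|\mathcal O|$ minus the size of the largest orbit on $\mathcal O$ of the stabiliser of a point of $\mathcal O$. Thus $N=1$ exactly in the $2$-transitive case. Call the colouring \emph{tame} if it has a large orbit and $N<\eps\sqrt n$.

In a tame colouring, the pairs in $\mathcal O^2$ outside the largest orbit on pairs form an equivalence relation $\sim$ with classes of size $N$. Indeed, this relation contains every invariant relation on $\mathcal O$ of degree less than $n/2$, and so it contains its own reverse and its own square.

We claim that each $\chi^{(i)}$ is tame with probability $1-O(\eps)$. Let $\zeta$ be the probability that it has a large orbit and is not tame. In that event it has an invariant relation $\Gamma$ on $\mathcal O$ whose degree $d$ lies between $\eps\sqrt n$ and $2|\mathcal O|/3$. (Take the complement of the largest orbit on pairs if that orbit has density at least $1/3$, and a suitable union of orbits otherwise.) All in-degrees equal $d$ too, so the mean of $|\Gamma(y)\cap\Gamma(y')|$ is $d^2/|\mathcal O|\leq2d/3$. Hence at least a ninth of the pairs $y,y'\in\mathcal O$ have $a:=|\Gamma(y)\setminus\Gamma(y')|\geq d/4$.

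Join $\chi^{(i)}$ to an independent copy and to a marked random point $x_0$. With probability at least $c\zeta^2$ both copies have such relations $\Gamma,\Gamma'$, and the set $W=\Gamma'(x_0)$ has size between $\eps\sqrt n$ and $2n/3$. The join separates $y$ and $y'$ whenever
\[ Z=|\Gamma(y)\cap W|-|\Gamma(y')\cap W|\]
is nonzero. By stability we may replace $W$ by $gW$ with $g\sim\nu$. The first four moments of $Z$ are then within $n^{-90}$ of those for a uniformly random set of size $|W|$. For such a set, with $v=a|W|/n\geq\eps^2/4$, we have
\[ \E Z^2\geq2v/3,\qquad\E Z^4\leq2v+12v^2,\]
the latter by comparison with sampling with replacement \cite[Theorem 4]{hoeffding}. Thus $\P(Z\neq0)\geq(\E Z^2)^2/\E Z^4\geq c\eps^2$. Now \eqref{rare} gives $\zeta^2\eps^2=O(\eps^5)$, which proves the claim.

\medskip
\emph{Step 4: the blocks grow too fast.} Suppose that $\chi^{(i)}$ is tame, with data $\mathcal O,N,\sim$, and that $\chi_{i+1}$ is tame with classes of size at least $2$. Choose a fixed-point-free permutation $\sigma$ of the large orbit $\mathcal O'$ of $\chi_{i+1}$ which preserves each of its classes. A \emph{collision} is an ordered pair $y\neq y'$ with $y\sim y'$ and $\sigma y\sim\sigma y'$.

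Translate $\chi_{i+1}$ and $\sigma$ by $g\sim\nu$. Each pair for which $y,y',\sigma y,\sigma y'$ are distinct gives a collision with probability $O(N^2/n^2)$. Each of the $O(n)$ other pairs does so with probability $O(N/n)$. The expected number of collisions is therefore $O(N^2)=O(\eps^2n)$. So outside an event of probability $O(\eps)$, there is a choice of $\sigma$ with at most $\eps n$ collisions.

Suppose that there is such a choice and that $\chi^{(i+1)}$ is also tame, with data $\mathcal O'',N''$. There are at least $(1-3\eps)nN^2$ triples $(x,y,z)$ with $x\sim y$ and $\sigma y\sim z$. Discard those in which one of $x,y,\sigma y,z$ lies outside $\mathcal O''$, or in which $y$ belongs to a collision. At least $(1-8\eps)nN^2$ triples remain, and they give distinct pairs $(x,z)$. The equivalence relations of $\chi^{(i)}$ and $\chi_{i+1}$, restricted to $\mathcal O''$, are invariant under $\Aut(\chi^{(i+1)})$ and have degree less than $n/2$. So in each of these pairs, $x$ and $z$ are equivalent for $\chi^{(i+1)}$. Hence $N''\geq0.9N^2$.

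By Steps 2 and 3, all the suppositions in this step hold simultaneously for every $i<u$ with probability at least $(8r)^{-u}-O(u\eps)>0$. The classes of $\chi^{(u)}$ then have size at least $1.8^{2^{u-1}}>n$. This is the desired contradiction.
\end{proof}

\section{An initial growth estimate}\label{initial-sec}

To start the process we need a ball of size about $\exp(L^2\log L)$. The only property of $\Alt(n)$ used for this is its simplicity.

\begin{proposition}\label{initial}
There is a constant $M$ with the following property. Put $\ell(F)=M\sqrt F\log^2F$. Let $S$ generate a non-abelian finite simple group $G$, let $F\geq3$ be an integer, and let $m=\lceil e^{\ell(F)}\rceil$. Then either $S^m=G$ or $|S^m|>e^F$.
\end{proposition}

The outline follows the proofs of Gromov's theorem by Kleiner \cite{kleiner} and Shalom--Tao \cite{st}. Slow growth gives an approximate affine action of small dimension, and passing to elements which act trivially reduces the growth. We find the action from the covariance of a cocycle, as do Ozawa \cite{ozawa} and Erschler--Ozawa \cite{eo}. The cocycle comes from an eigenfunction, as in Lee--Peres \cite{lp}.

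We argue by induction on $F$. Write $\ell=\ell(F)$, and suppose that $S^m\neq G$ and $|S^m|\leq e^F$. Since $|S^m|>m$ we have $\ell<F$, so $F$ is large if $M$ is. Put
\[ J=\lceil2\log F\rceil,\qquad\Delta=\frac{\ell}{100(J+1)}\geq\frac{M\sqrt F\log F}{400}.\]
A quantity is \emph{negligible} if it is at most $F^{O(1)}e^{-\Delta}$ in absolute value.

If each of $x_1,\dots,x_p$ lies outside the group generated by its predecessors, then the $2^p$ ordered subproducts are distinct. Hence
\begin{equation}\label{cube}
\text{such a sequence in $S^{\lfloor e^{\ell/2}\rfloor}$ has fewer than $2F$ terms.}
\end{equation}
Call $(X,k)$ \emph{admissible} if $X\subseteq S^k$ generates $G$, $|X|\leq5F$ and $k\leq e^{\ell/10}$. By \eqref{cube} there is an admissible pair with $k=1$. Given $(X,k)$, define
\[ R_j=\frac{e^{\ell/10+10j\Delta}}k\quad(0\leq j\leq J),\qquad\Pi(X,k)=\sum_{j=0}^{J-1}\log\big|X^{\lfloor2R_je^{4\Delta}\rfloor}\big|.\]
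Then $0\leq\Pi\leq JF$.

\begin{lemma}\label{descent}
If $(X,k)$ is admissible, then there are an integer $d\geq1$ and a generating set $X'\subseteq S^{k'}$ with $|X'|\leq5F$ such that
\[ \log(k'/k)=O(Md\log^2F),\qquad\Pi(X',k')\leq\Pi(X,k)-d\Delta/10.\]
\end{lemma}

The proposition follows from this. Indeed, if we apply the lemma repeatedly, then the sum of the integers $d$ never exceeds $10JF/\Delta=O(\sqrt F/M)$. So $\log k$ remains $O(\sqrt F\log^2F)$, which is less than $\ell/10$ when $M$ is large. The pairs thus stay admissible for ever, although $\Pi$ drops by at least $\Delta/10$ each time.

It remains to prove Lemma \ref{descent}. Fix an admissible pair, and write $|g|$ for word length with respect to $X$. Let $\mu$ be the lazy measure on $X$, as in \S\ref{mixer-sec}, and let $g_t$ be the associated random walk. The Carne--Varopoulos bound \cite{carne} states that $\P(g_t=g)\leq2e^{-|g|^2/2t}$. It gives
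\begin{equation}\label{carne-eq}
\P(|g_t|>F^2\sqrt t)\leq2e^{F-F^4/2}\qquad(t\leq e^{\ell/2}).
\end{equation}

Let $\lambda>0$ be the spectral gap of $\mu$ on $G$, and put $i_0=\lfloor m/2k\rfloor$. As $X^{2i_0}\neq G$, we have $|X^{i_0}|\leq|G|/2$. Also $|X^{i+1}|\leq e^{F/i_0}|X^i|$ for some $i<i_0$. Testing against the indicator of $X^i$ shows that $\lambda\leq4F/i_0\leq e^{-3\ell/4}$.

Let $\pi$ be the real regular representation. Choose $v$ with $\pi(\mu)v=(1-\lambda)v$ and $2\lambda\|v\|^2=1$, and put $b(g)=\pi(g)v-v$. Then
\[ b(gh)=b(g)+\pi(g)b(h),\quad\|b(g)\|\leq F|g|,\quad\E\|b(g_t)\|^2\leq t,\quad\|\E b(g_t)\|\leq t\sqrt\lambda.\]
Define
\[ \Psi(Q)=\E_{s\sim\mu}\,\pi(s)Q\pi(s)^{-1},\qquad Q_0=\E_{s\sim\mu}\,b(s)\otimes b(s),\qquad Q_t=\Psi^tQ_0.\]
Each $Q_t$ is positive semidefinite of trace $1$, and its operator norm is nonincreasing in $t$. Let $\theta_j=\|Q_{\lceil R_j^2\rceil}\|$.

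\begin{lemma}[Dispersal]\label{dispersal}
Let $0\leq j\leq J$, and put $R=R_j$, $r=Re^\Delta$, $\eta=R^{-1}e^{-9\Delta}$ and $\kappa=\theta_j+2F^{-2}$. Let $P$ be an orthogonal projection with $\|\pi(s)P-P\pi(s)\|\leq\eta$ for all $s\in X$, and suppose that $\tau:=\tr(PQ_0)\geq F^{-2}$. Then for some $t\leq F^3R^2e^{6\Delta}$ and all vectors $y$,
\[ \P(\|Pb(g_t)-y\|\leq r)\leq2e^{-\tau\Delta/\kappa}+e^{-F^2}.\]
\end{lemma}

\begin{proof}
Put $t_0=F^2\lceil R^2\rceil$ and $t=t_0\lceil e^{6\Delta}\rceil$, and divide the walk into blocks of $t_0$ steps. Expanding one step at a time gives
\[ \E\,b(g_{t_0})\otimes b(g_{t_0})=\sum_{i<t_0}Q_i+E,\]
where the cross terms $E$ have trace norm at most $2t_0\sqrt{\lambda t_0}\leq2t_0e^{-\ell/8}$. Fix $g$ with $|g|\leq F^2\sqrt t$. The increment $Z=P\pi(g)b(h)$ over a block $h$ starting from $g$ then satisfies
\begin{equation}\label{moments}
\|\E Z\|\leq t_0\sqrt\lambda,\qquad\|\E\,Z\otimes Z\|\leq\kappa t_0,\qquad\E\|Z\|^2\geq\tfrac34\tau t_0.
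\end{equation}
For the last bound, note that $\tr(P\pi(g)Q_i\pi(g)^{-1})\geq\tau-\eta\,\E|gg_i|$, and that the error here is negligible by \eqref{carne-eq}.

Let $p=\tau/2\kappa$. After $i$ blocks put
\[ y_i=Pb(g_{it_0})-y,\qquad w_i=r^2+\kappa(t-it_0),\qquad f_i=(r^2/w_i)^{p/2}e^{-\|y_i\|^2/2w_i}\leq1.\]
We claim that $\E f_{i+1}\leq\E f_i+e^{-F^3}$. By \eqref{carne-eq} we may disregard the events $|g_{it_0}|>F^2\sqrt t$ and $\|Z\|>F^3\sqrt{t_0}$, both here and in the moments \eqref{moments}. If $\|y_i\|>F^2\sqrt{w_i}$ then $f_{i+1}\leq e^{-F^4/4}$. Otherwise write $w=w_i$ and $\sigma=t_0/w$, and note that $\sqrt\sigma$ is negligible. Taylor expansion gives
\[ \frac{f_{i+1}}{f_i}=1-\frac{\langle y_i,Z\rangle}w+\frac{\langle y_i,Z\rangle^2-\kappa t_0\|y_i\|^2}{2w^2}+\frac{p\kappa t_0-\|Z\|^2}{2w}+O(F^{O(1)}\sigma^{3/2}).\]
Take conditional expectations and use \eqref{moments}. The linear term contributes at most $\sigma F^2\sqrt{\lambda w}$, a negligible multiple of $\sigma$. The next term contributes at most $0$, and the one after it at most $-\sigma\tau/8$. The claim follows.

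Initially $f_0\leq(r^2/\kappa t)^{p/2}\leq e^{-2p\Delta}$. At the end, $f_i\geq e^{-1/2}$ on the event in question. The lemma follows by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{descent}]
\emph{An almost invariant subspace.} Apply Lemma \ref{dispersal} with $P=1$. Some value of $g_t$ has probability at least $e^{-F}$, so $\Delta/\kappa\leq F+2$. Thus $\Delta/3F\leq\theta_j\leq1$ for all $j$. Since $2^J>F$, there is $j<J$ with $\theta:=\theta_{j+1}\geq\theta_j/2$. We use the notation $R,r,\eta,\kappa$ of Lemma \ref{dispersal} for this $j$, so that $\kappa\leq4\theta$.

Let $t_1=\lceil R_{j+1}^2\rceil$, let $\xi$ be a top unit eigenvector of $Q_{t_1}$, and put $V=\Psi^{t_1}(\xi\otimes\xi)$. Then $\tr V=1$ and $\tr(VQ_0)=\theta$. As $\Psi$ is a positive semidefinite contraction for the Hilbert--Schmidt inner product,
\[ \E_{s\sim\mu}\|\pi(s)V-V\pi(s)\|_{\mathrm{HS}}^2\leq2\max_{0\leq x\leq1}(1-x)x^{2t_1}\leq1/t_1.\]
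Write $V=\sum_da_dP_d$, where $P_d$ projects onto the first $d$ eigenvectors and $a_d\geq0$ is the gap between the $d$th eigenvalue and the next. Then $\sum_dda_d=1$ and $\sum_da_d\tr(P_dQ_0)=\theta$. The indices with $\tr(P_dQ_0)\geq\theta d/2$ contribute at least $\theta/2$ to the last sum, and they satisfy $d\leq2/\theta$. So one of them has $a_d\geq\theta^2/4$. Fix this $d$, noting that $d\leq6F/\Delta$, and put $P=P_d$. Comparing matrix entries in the eigenbasis, we get
\[ \|\pi(s)P-P\pi(s)\|\leq4\theta^{-2}\sqrt{10F/t_1}\leq\eta\qquad(s\in X).\]
Put $\beta=Pb$ and $\Lambda=Re^{4\Delta}$. Lemma \ref{dispersal} applies with $\tau/\kappa\geq d/8$. Together with \eqref{carne-eq}, it gives a set $\mathcal E\subseteq X^{\lfloor\Lambda\rfloor}$ of at least $e^{d\Delta/10}$ elements whose images under $\beta$ are more than $r$ apart.

\emph{Elements acting almost trivially.} Let $N(g)=\|P(\pi(g)-1)\|$. Then
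\begin{equation}\label{comm}
N(xgx^{-1})\leq N(g)+2|x|\eta,\qquad N([g,h])\leq2N(g)N(h)+2(|g|+|h|)\eta.
\end{equation}
For the second inequality, expand $\pi(gh)-\pi(hg)$ as the ring commutator of $\pi(g)-1$ and $\pi(h)-1$, and insert $P+(1-P)$ between the factors.

Since $d=O(\sqrt F/(M\log F))$, we have $5d^2<F$ and $\ell(5d^2)=O(\sqrt F\log F)\leq\Delta/2$. Let $m_1=\lceil e^{\ell(5d^2)}\rceil$. The induction hypothesis gives $|X^{m_1}|>e^{5d^2}$. The unit ball of $d\times d$ matrices in the operator norm can be covered by $81^{d^2}$ sets of diameter $1/20$. So there are distinct $g,g'\in X^{m_1}$ with $\|P\pi(g)P-P\pi(g')P\|\leq1/20$. The element $h_0=gg'^{-1}\neq1$ then has $N(h_0)\leq1/20+2m_1\eta\leq1/10$.

We now use simplicity, through an argument of Milnor \cite{milnor}. Let $h\neq1$ have $|h|\leq e^\Delta$, and let $G_i$ be generated by the conjugates $xhx^{-1}$ with $|x|\leq i$. By \eqref{cube}, $G_i=G_{i+1}$ for some $i\leq2F$. This subgroup is normal, so $G_{2F}=G$. In particular, one of these conjugates does not commute with $h$.

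We may therefore define $h_{i+1}=[h_i,x_ih_ix_i^{-1}]\neq1$ with $|x_i|\leq2F$, for $i=O(\log F)$. We have $|h_i|\leq l_i:=5^i(2m_1+8F)\leq e^\Delta$. By \eqref{comm}, $N(h_{i+1})\leq2N(h_i)^2+7l_i\eta$, and so by induction
\[ N(h_i)\leq\tfrac14(0.4)^{2^i}+2l_i\eta.\]
For some $i=O(\log F)$ this is at most $3l_i\eta$. Put $l=l_{i+2}=F^{O(1)}m_1$, and let $Y\subseteq X^l$ consist of the identity and the elements $xh_{i+1}^{\pm1}x^{-1}$ with $|x|\leq2F$. Then $Y$ generates $G$. Each of its elements is a commutator $[g,h]$ with $|g|,|h|\leq l$ and $N(g),N(h)=O(l\eta)$.

\emph{The drop in growth.} The cocycle identity gives
\[ \beta(gz)=\beta(g)+\beta(z)+O(N(g)F|z|).\]
Hence $\beta(ghz)-\beta(hgz)=O(l\eta F\Lambda)$ for $g,h$ as above and $|z|\leq4\Lambda$. Replacing $z$ by $(hg)^{-1}z$, we obtain
\[ \|\beta(yz)-\beta(z)\|=O(l\eta F\Lambda)\qquad(y\in Y,\ |z|\leq2\Lambda).\]
Multiplying an element of $\mathcal E$ on the left by an element of $Y^{\lfloor\Lambda/l\rfloor}$ therefore moves its image under $\beta$ by $O(\eta F\Lambda^2)=O(FRe^{-\Delta})<r/2$. All these products are thus distinct, and
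\[ \big|X^{\lfloor2\Lambda\rfloor}\big|\geq e^{d\Delta/10}\,\big|Y^{\lfloor\Lambda/l\rfloor}\big|.\]
Use \eqref{cube} to choose a generating set $X'\subseteq Y$ with $|X'|\leq5F$, and put $k'=2lk$. The $j$th term of $\Pi$ drops by at least $d\Delta/10$, and no other term increases. Finally $\log(2l)\leq\ell(5d^2)+O(\log F)=O(Md\log^2F)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof-sec}

If $S$ generates $\Sym(n)$ then $S^3\cap\Alt(n)$ generates $\Alt(n)$, by Schreier's lemma. So it is enough to treat $\Alt(n)$. Let $S$ be a generating set. Passing to a subset, we may assume that $|S|\leq2\log_2n!+1\leq n^2$. Call a radius \emph{short} if it is $n^{O((\log L)^{5/2})}$.

Apply Proposition \ref{initial} with $F$ a sufficiently large constant multiple of $L^2\log L$. Since $\ell(F)=O(L(\log L)^{5/2})$, some ball of short radius satisfies \eqref{ball} with $R=\lceil10^4L\rceil$. By Proposition \ref{mixers}, a ball of short radius supports an $R$-mixer. By Proposition \ref{model}, a ball of short radius has at least $\exp(L^{\max(7,C_*)})$ elements. A second application of Proposition \ref{mixers} then gives an $\lceil L^5\rceil$-mixer. Hence there is a short $m_0$ such that $S^m$ satisfies the hypotheses of Theorem \ref{product} for all $m\geq m_0$.

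Let $m_i=m_0\lfloor L^{12}\rfloor^i$ and $f_i=\log|S^{m_i}|$. As long as $S^{2m_i}$ contains no small permutation, Theorem \ref{product} gives
\[ \log f_{i+1}\geq(1+c/L)\log f_i.\]
Since $1\leq\log f_i\leq2L$, this can happen only $O(L\log L)$ times. So there is a small permutation in a ball of radius $m_0n^{O((\log L)^2)}$, which is short. Applying Theorem \ref{bbs-thm} to this ball completes the proof.\qed

\section{Applications and further remarks}\label{app-sec}

Eberhard, Maini, Sabatini and Tracey \cite{emst} have bounded the diameter of a permutation group in terms of its composition factors. Combining their work with ours gives the following result, which does depend on the classification.

\begin{theorem}[Transitive groups]
Every transitive group $G\leq\Sym(n)$ has diameter at most $n^{O((\log\log n)^{5/2})}$.
\end{theorem}

\begin{proof}
By \cite[Corollary 1.5]{emst}, $\diam(G)=O(n^{32+7\theta})$ provided that $\theta\geq1$ and $\diam(T)\leq d(T)^\theta$ for every non-abelian composition factor $T$. Here $d(T)\leq n$ is the least degree of a faithful permutation representation of $T$. For alternating $T$ we may take $\theta=O((\log\log n)^{5/2})$, by Theorem \ref{main}. For classical $T$ with natural module $V$ we have $|V|\leq d(T)^{O(1)}$, and $\diam(T)\leq|V|^{O((\log\dim V)^2)}$ by \cite{hmpq}. So $\theta=O((\log\log n)^2)$ suffices for these. All other $T$ satisfy $|T|\leq d(T)^{O(1)}$.
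\end{proof}

The lazy random walk on a Cayley graph has spectral gap at least $c/(|S|\diam(G)^2)$. Consequently, for every generating set $S$ of a transitive group of degree $n$, the walk mixes in time $|S|\,n^{O((\log\log n)^{5/2})}$.

We end by indicating what separates Theorem \ref{main} from Babai's conjecture for $\Alt(n)$. The exponent $5/2$ comes from the construction of the first mixer; the later stages cost only $n^{O((\log\log n)^2)}$. One factor of $\log\log n$ in that bound is due to the polylogarithmic length of the products in Theorem \ref{product}. The other is due to the size of the gain. A set of size $n^K$ grows by a factor $K^{cK}$, since our commutators are found inside the symmetric group on about $K$ points. When $K=n^{o(1)}$ this is much less than the gain of $n^{cK}$ which, with products of bounded length, would make this stage polynomial.

\begin{thebibliography}{99}

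\bibitem{as} E. Abbe and C. Sandon, \emph{A proof that Reed--Muller codes achieve capacity on symmetric channels}, Proc. 64th IEEE FOCS (2023).

\bibitem{babai} L. Babai, \emph{On the order of doubly transitive permutation groups}, Invent. Math. \textbf{65} (1982).

\bibitem{bbs} L. Babai, R. Beals and \'A. Seress, \emph{On the diameter of the symmetric group: polynomial bounds}, Proc. 15th ACM--SIAM SODA (2004).

\bibitem{bs88} L. Babai and \'A. Seress, \emph{On the diameter of Cayley graphs of the symmetric group}, J. Combin. Theory Ser. A \textbf{49} (1988), 175--179.

\bibitem{bs92} L. Babai and \'A. Seress, \emph{On the diameter of permutation groups}, European J. Combin. \textbf{13} (1992), 231--243.

\bibitem{bochert} A. Bochert, \emph{Ueber die Zahl der verschiedenen Werthe, die eine Function gegebener Buchstaben durch Vertauschung derselben erlangen kann}, Math. Ann. \textbf{33} (1889).

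\bibitem{bk} J. Bourgain and G. Kalai, \emph{Influences of variables and threshold intervals under group symmetries}, Geom. Funct. Anal. \textbf{7} (1997).

\bibitem{bgt-announce} E. Breuillard, B. Green and T. Tao, \emph{Linear approximate groups}, Electron. Res. Announc. Math. Sci. \textbf{17} (2010).

\bibitem{bgt} E. Breuillard, B. Green and T. Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. \textbf{21} (2011), 774--819.

\bibitem{carne} T. K. Carne, \emph{A transmutation formula for Markov chains}, Bull. Sci. Math. \textbf{109} (1985).

\bibitem{delsarte} P. Delsarte, \emph{An algebraic approach to the association schemes of coding theory}, Philips Res. Rep. Suppl. \textbf{10} (1973).

\bibitem{emst} S. Eberhard, E. Maini, L. Sabatini and G. Tracey, \emph{Diameter bounds for arbitrary finite groups and applications}, arXiv:2604.15303.

\bibitem{eo} A. Erschler and N. Ozawa, \emph{Finite-dimensional representations constructed from random walks}, Comment. Math. Helv. \textbf{93} (2018).

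\bibitem{hmpq} Z. Halasi, A. Mar\'oti, L. Pyber and Y. Qiao, \emph{An improved diameter bound for finite simple groups of Lie type}, Bull. Lond. Math. Soc. \textbf{51} (2019).

\bibitem{helfgott} H. A. Helfgott, \emph{Growth and generation in $\mathrm{SL}_2(\mathbb Z/p\mathbb Z)$}, Ann. of Math. \textbf{167} (2008).

\bibitem{helfgott-unified} H. A. Helfgott, \emph{Growth in linear algebraic groups and permutation groups: towards a unified perspective}, arXiv:1804.03049.

\bibitem{hs} H. A. Helfgott and \'A. Seress, \emph{On the diameter of permutation groups}, Ann. of Math. \textbf{179} (2014), 611--658.

\bibitem{hoeffding} W. Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. \textbf{58} (1963).

\bibitem{kleiner} B. Kleiner, \emph{A new proof of Gromov's theorem on groups of polynomial growth}, J. Amer. Math. Soc. \textbf{23} (2010).

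\bibitem{lp} J. R. Lee and Y. Peres, \emph{Harmonic maps on amenable graphs and a diffusive lower bound for random walks}, Ann. Probab. \textbf{41} (2013).

\bibitem{milnor} J. Milnor, \emph{Growth of finitely generated solvable groups}, J. Differential Geom. \textbf{2} (1968).

\bibitem{ozawa} N. Ozawa, \emph{A functional analysis proof of Gromov's polynomial growth theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem{pyber} L. Pyber, \emph{On the orders of doubly transitive permutation groups, elementary estimates}, J. Combin. Theory Ser. A \textbf{62} (1993).

\bibitem{ps} L. Pyber and E. Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem{rt} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. 23rd ACM--SIAM SODA (2012).

\bibitem{st} Y. Shalom and T. Tao, \emph{A finitary version of Gromov's polynomial growth theorem}, Geom. Funct. Anal. \textbf{20} (2010).

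\end{thebibliography}

\end{document}
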